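\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Ancient solutions out of simplices]{Existence and uniqueness of compact ancient solutions to the Ricci flow out of simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Euclidean simplex with non-obtuse dihedral angles gives rise to $\kappa$-noncollapsed ancient Ricci flows on spheres with positive curvature operator. These exist in every dimension $n\geq5$, have linearly growing diameter, and are not asymptotic to round cylinders. Conversely, without assuming any symmetry, we prove that a compact simply connected $\kappa$-solution which converges at a polynomial rate to a product of a Euclidean space and round spheres is a product of these solutions and round spheres.
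\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns solutions of the Ricci flow $\partial_t g=-2\,\ric$ that are defined for all sufficiently negative times. Perelman \cite{Per1} showed that three-dimensional singularities are modeled on ancient solutions of the following kind, and it is a basic problem to list them in every dimension.

\begin{definition}
A \emph{$\kappa$-solution} is a complete, nonflat ancient solution which has bounded, nonnegative curvature operator and is $\kappa$-noncollapsed on all scales.
\end{definition}

In dimension three the list is known \cite{Bre,ABDS,BDS}. Up to quotients, it consists of the sphere, the cylinder, the Bryant soliton, and Perelman's oval \cite{Per2}. Brendle and Naff \cite{BN} and Brendle, Daskalopoulos, Naff and Sesum \cite{BDNS} proved that the list is the same for $n\geq4$ if the isotropic curvature is uniformly positive. By a result of Hebbar \cite{Heb}, this hypothesis holds whenever the asymptotic shrinker is $\R\times S^{n-1}$.

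Without this hypothesis there are further examples: the flying wings of Lai \cite{Lai}, and the ovals of Buttsworth \cite{But} and Haslhofer \cite{Has}. Haslhofer conjectured a complete list in dimension four; see \cite{Fang,Deng} for the steady case. In higher dimensions, the asymptotics of symmetric ovals are studied in \cite{DDSZ}. Bamler and Lai \cite{BL2} analyzed general ancient flows asymptotic to a round cylinder $\R^k\times S^{n-k}$. They proved that the deviation from the cylinder decays either like $|t|^{-1/2}$ or like $1/\log|t|$. In the first case a $\kappa$-solution is a Bryant soliton times a Euclidean factor, and in the second case they constructed ovals with all admissible asymptotics.

The compact examples in these works are all asymptotic to round cylinders. However, the asymptotic shrinker of a $\kappa$-solution may have several compact factors \cite{MW}. To our knowledge, the only compact $\kappa$-solutions known to have such a shrinker were locally products. We will see that there are many others. We classify those that correspond to the first alternative of Bamler and Lai.

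Throughout the paper, $k\geq1$ and $N=S^{m_1}\times\dots\times S^{m_l}$ with $m_i\geq2$. We let $g_i$ be the round metric on $S^{m_i}$ with $\ric=\frac12g_i$, and we put
\[\bar g=|dy|^2+\sum_i g_i\ \text{ on }\R^k\times N,\qquad \sG=\prod_i SO(m_i+1).\]

\begin{definition}\label{fast}
A $\kappa$-solution $(M,g(t))$ \emph{converges fast} to $\R^k\times N$ if the following holds. For some $\eps>0$ and all very negative $t$ there are embeddings $\Psi_t:\{|y|\leq|t|^\eps\}\times N\to M$, smooth in $t$, such that the quantities
\[h=|t|^{-1}\Psi_t^*g(t)-\bar g,\qquad W=|t|\,\Psi_t^*(\partial_t\Psi_t)+\tfrac12y\]
satisfy $|\nabla^jh|+|\nabla^jW|\leq C_j|t|^{-\eps}(1+|y|)^{p_j}$ for each $j\geq0$ and suitable $C_j,p_j$.
\end{definition}

Both quantities vanish for the shrinker itself. We will show that a solution which converges fast has \emph{slopes} $b_1,\dots,b_l\in\R^k$. This means that, in suitable coordinates $z=|t|^{1/2}y$, the metric is to leading order
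\begin{equation}\label{model}
|dz|^2+\sum_i(|t|+b_i\cdot z)\,g_i.
\end{equation}
The $i$-th sphere in \eqref{model} shrinks to a point on a face of the polyhedron $|t|P$, where $P=\{z:1+b_i\cdot z\geq0\text{ for all }i\}$. The dihedral angles of $P$ are non-obtuse if $b_i\cdot b_j\leq0$ for $i\neq j$. Our first result says that this picture is realized.

\begin{theorem}\label{existence}
Let $l=k+1$, and suppose that $P$ is a $k$-simplex with non-obtuse dihedral angles. Let $n=k+\sum m_i$. Then there is a $\sG$-invariant $\kappa$-solution on $S^n$ with positive curvature operator which converges fast to $\R^k\times N$ with slopes $b_1,\dots,b_l$. Its diameter is comparable to $|t|$ as $t\to-\infty$, and $\max R(\cdot,t)$ is bounded away from zero.
\end{theorem}

We call these flows \emph{simplex solutions}. The converse is proved in two steps.

\begin{theorem}\label{symmetry}
Let $(M,g(t))$ be a compact, simply connected $\kappa$-solution which converges fast to $\R^k\times N$. Then $\sG$ acts isometrically on $(M,g(t))$ with principal orbit $N$.
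\end{theorem}

\begin{theorem}\label{uniqueness}
Every solution as in Theorem \ref{symmetry} is isometric to a product of time translates of simplex solutions and shrinking round spheres. The slopes determine the solution up to isometry and time translations of the factors.
\end{theorem}

Together, these theorems give a classification on $S^n$.

\begin{corollary}\label{classification}
Consider the $\kappa$-solutions on $S^n$ which converge fast to a space of the form $\R^k\times N$, up to isometry, time translation and parabolic rescaling. They correspond bijectively to the similarity classes of non-obtuse simplices with a marked interior point, whose faces carry labels $m_i\geq2$ with $k+\sum m_i=n$. Such solutions exist if and only if $n\geq5$.
\end{corollary}

On $S^5$ we obtain a one-parameter family asymptotic to $\R\times S^2\times S^2$. On $S^n$ the largest family has $\binom{k+2}{2}-2$ parameters, where $k=\lfloor\frac{n-2}{3}\rfloor$. So the number of parameters grows quadratically with $n$. We do not treat solutions that converge slowly, noncompact solutions, or shrinkers with a factor that is not a round sphere.

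For mean curvature flow the situation is different. Ancient asymptotically cylindrical flows were classified by Bamler and Lai \cite{BL1}; see also \cite{CDZ}, and \cite{CH} for the distinction between fast and slow convergence. The compact noncollapsed ones are spheres and ovals, and depend on fewer than $n$ parameters up to scaling. Polytopes do occur, in the work of Bourni, Langford and Tinaglia \cite{BLT}, but the resulting flows are collapsed.

The main difficulty in Theorem \ref{uniqueness} is that nothing is known in advance about the geometry near the faces and corners of the simplex. We never determine it. Instead, we cut these regions off along an explicit path of metrics with nonnegative curvature operator. A linear estimate shows that this has a negligible effect at later times.

Several tools come from earlier work. The use of the Ricci tensor as a barrier, and of the heat equation for vector fields, is due to Brendle \cite{Bre}. The idea of controlling the linearized equation by powers of the curvature is due to Bamler and Kleiner \cite{BK}. The equation $\partial_tu=\Delta u+Ru$ was exploited in \cite{BCW}. We also use a comparison principle of Lee and Tam \cite{LT}. Our initial data are intersections of quadrics, of a kind familiar from toric topology \cite{BP}.

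The paper is organized as follows. Section \ref{prelim} collects background material, and Section \ref{linear} contains the linear estimate. In Section \ref{asympt} we determine the asymptotics in the cylindrical region. Theorem \ref{symmetry} is proved in Section \ref{sym}, and Section \ref{apriori} gives estimates for symmetric solutions. In Section \ref{overview} we reduce Theorem \ref{uniqueness} to two propositions, which are proved in Section \ref{cutting}. Theorem \ref{existence} is proved in Section \ref{construction}, whose arguments do not depend on Sections \ref{overview} and \ref{cutting}.

\section{Preliminary results on $\kappa$-solutions and warped products}\label{prelim}

We write $\Box=\partial_t-\Delta$, and we denote by $\nu_{p,t;s}$ the conjugate heat kernel measure at time $s$ based at $(p,t)$. On a closed flow with nonnegative curvature operator starting at time $-T$, Hamilton's Harnack inequality \cite{Ham} shows that $(t+T)R$ is nondecreasing in $t$.

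\begin{proposition}[Perelman]\label{compactness}
Consider closed flows on $[-T_j,t_j]$, $t_j\leq0$, which have nonnegative curvature operator and are $\kappa$-noncollapsed on scales below $\sqrt{T_j}$. Suppose $(t_j+T_j)R(p_j,t_j)\to\infty$. After rescaling around $(p_j,t_j)$ by $R(p_j,t_j)$, a subsequence converges smoothly to a complete, nonflat, $\kappa$-noncollapsed ancient solution.
\end{proposition}

This is the part of the proof of \cite[Theorem 11.7]{Per1} that holds in all dimensions. No global curvature bound for the limit is claimed.

\begin{proposition}\label{kernel}
On a closed Ricci flow with $R\geq0$, the measures $\nu_s=\nu_{p,t;s}$ have the following properties.
\begin{itemize}
\item[(i)] $\int R\,d\nu_s\leq\frac{n}{2(t-s)}$ and $\int_s^t\int R^2\,d\nu_{s'}\,ds'\leq\frac n2R(p,t)$.
\item[(ii)] If $f$ is $1$-Lipschitz for $g(s)$, then $\nu_s(f\geq\int f\,d\nu_s+r)\leq e^{-r^2/4(t-s)}$.
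\item[(iii)] $|\nabla_p\int f\,d\nu_{p,t;s}|\leq C(t-s)^{-1/2}\|f\|_{L^{4/3}(\nu_s)}$.
\item[(iv)] Suppose the flow is a $\kappa$-solution and the reduced distance from $(p,t)$ to $(q,s)$ is at most $A$. Put $d=d_{g(s)}(q,\cdot)$. Then, with constants depending on $A$ and the solution,
\[\nu_s(d\geq r)\leq Ce^{-cr^2/(t-s)},\qquad R(\cdot,s)\leq\frac{C}{t-s}\Big(1+\frac{d^2}{t-s}\Big).\]
\end{itemize}
\end{proposition}

Part (i) follows from $\Box R\geq\frac2nR^2$. Part (ii) is in \cite{HN}, and (iii) follows from \cite[Proposition 4.2]{Bam}. The curvature bound in (iv) is in \cite[Section 7.2]{Per1}. The tail bound follows from Perelman's lower bound for the heat kernel, the Gaussian bounds in \cite{Bam}, and the boundedness of the entropy \cite{Zha}.

We call $\partial_th=\Delta_Lh$ the \emph{Lichnerowicz equation}. It is satisfied by $\ric$ and by $g+2(t+T)\ric$. It is also satisfied by $\nabla^2\zeta$ if $\Box\zeta=0$, and by $\cL_Yg$ if $\partial_tY=\Delta Y+\ric(Y)$. On a closed flow with nonnegative sectional curvature it preserves the inequality $h\geq0$. The derivative of a family of Ricci flows agrees, up to a Lie derivative of the metric, with the solution of the Lichnerowicz equation that has the same initial value.

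We say that a closed manifold $M$ is \emph{rotationally symmetric} if $\sG$ acts isometrically with principal orbit $N$. The \emph{base} $B=M/\sG$ is then a compact orbifold with boundary, of dimension $k$. Over its regular part the metric is locally $g_B+\sum x_ig_i$. The function $x_i$ is smooth on $M$, being a sum of squared lengths of Killing fields. The radius of the $i$-th sphere is $u_i=\sqrt{2(m_i-1)x_i}$.

The curvature operator of a warped product $g'+u^2g_{S^m}$ has three blocks, given by $\Rm_{g'}$, $-\nabla^2u/u$ and $(1-|\nabla u|^2)/u^2$. Hence, if $M$ has nonnegative curvature operator, then $B$ is nonnegatively curved and
\begin{equation}\label{signs}
u_i\text{ is concave on }B,\qquad|\nabla u_i|\leq1,\qquad\langle\nabla x_i,\nabla x_j\rangle\leq0\quad(i\neq j).
\end{equation}
For a unit vector $e$ tangent to the $i$-th sphere,
\begin{equation}\label{ricci}
2\,\ric(e,e)=x_i^{-1}-\Delta\log x_i.
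\end{equation}
Under the Ricci flow this gives
\begin{equation}\label{xeq}
\Box\log x_i=-x_i^{-1},\qquad\Box x_i=-1-F_i,\qquad F_i:=x_i^{-1}|\nabla x_i|^2\leq2.
\end{equation}
The zero set of $x_i$ has codimension at least three, so these identities hold in the sense of distributions on $M$.

\section{A localized estimate for the linearized equation}\label{linear}

\begin{proposition}\label{key}
Given $n,\kappa,A$, there are $C$ and $\gamma\in(0,\frac15)$ with the following property. Let $T\geq2$, and let $g(t)$, $t\in[-T,t_1]$, $t_1\leq0$, be a closed flow with nonnegative curvature operator. Assume that it is $\kappa$-noncollapsed on scales below $\sqrt T$, that $R\leq T^A$, and that $\vol(g(-T))\leq T^A$. If $h$ solves the Lichnerowicz equation and $|h(-T)|\leq1_E$, then
\[|h|\leq T^C\,\Pi^\gamma,\qquad\text{where }\Pi(p,t)=\nu_{p,t;-T}(E).\]
\end{proposition}

\textbf{Proof.} We have $\Box|h|\leq V|h|$. Here $V$ is the maximum of $2\sum_{a\neq b}K_{ab}h_ah_b$ over all orthonormal frames and all unit vectors $(h_a)$, and $K_{ab}$ are the sectional curvatures. Since $2h_ah_b\leq1$, we have $V\leq R$. If equality holds and $R>0$, then only one plane of the frame is curved, so the curvature operator has rank one.

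Put $\sigma=t+T$. We claim that there are $\Lambda,C_0,\eta>0$ such that, wherever $\sigma R\geq\Lambda$, we have $|\nabla R|^2\leq C_0R^3$ and
\begin{equation}\label{alternative}
V\leq(1-\eta)R\qquad\text{or}\qquad2|\ric|^2\geq\tfrac78R^2,\ \ |\nabla R|^2\leq\tfrac18R^3.
\end{equation}
The gradient bound follows from Proposition \ref{compactness}. If \eqref{alternative} fails along a sequence with $\Lambda\to\infty$ and $\eta\to0$, then the limit has rank one at the base point. By the strong maximum principle, its universal cover is the product of a surface and a flat factor. A nonflat, complete, noncollapsed ancient solution in dimension two is a round sphere \cite[Section 11]{Per1}. So $2|\ric|^2=R^2$ and $\nabla R=0$ in the limit, a contradiction.

Let $u$ solve $\Box u=Ru$ with $u(-T)=1$. Then $u\geq1$, and $\int u$ is constant in time. The mean value inequality at scale $T^{-A/2}$ gives $u\leq T^C$. Next let $\phi=\sigma^{-1}\Theta(\sigma R)$, where $\Theta$ is smooth, positive and nondecreasing, is constant on $[0,\Lambda]$, and is the identity on $[2\Lambda,\infty)$. Define
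\[w=(1-5\gamma)\log u+\gamma\log\Pi+8\gamma\log\phi+C_1\log\sigma.\]
The Cauchy--Schwarz inequality with weights $1-5\gamma$, $\gamma$, $4\gamma$ gives
\[|\nabla w|^2\leq(1-5\gamma)|\nabla\log u|^2+\gamma|\nabla\log\Pi|^2+16\gamma|\nabla\log\phi|^2.\]
Since $\Box\Pi=0$, it follows that
\[e^{-w}\,\Box e^w=\Box w-|\nabla w|^2\geq(1-5\gamma)R+8\gamma\,\Box\log\phi-16\gamma|\nabla\log\phi|^2+C_1\sigma^{-1}.\]
Where $\sigma R\geq2\Lambda$, the right hand side is at least
\[(1-5\gamma)R+16\gamma\frac{|\ric|^2}{R}-8\gamma\frac{|\nabla R|^2}{R^2}.\]
In the first case of \eqref{alternative} this is at least $V$ if $(5+8C_0)\gamma\leq\eta$. In the second case it is at least $(1+\gamma)R\geq V$. Where $\sigma R\leq2\Lambda$, the quantities $V$, $-\Box\log\phi$ and $|\nabla\log\phi|^2$ are at most $C/\sigma$. So for large $C_1$ we have $\Box e^w\geq Ve^w$ everywhere.

For $\sigma\leq T^{-A}$ we have $|h|\leq e\,\Pi$, because $V\leq T^A$. Hence $|h|\leq T^Ce^w$ when $\sigma=T^{-A}$. By the maximum principle this persists, and $e^w\leq T^C\Pi^\gamma$ for $\sigma\geq T^{-A}$. \qed

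\section{Asymptotics in the cylindrical region}\label{asympt}

Let $(M,g(t))$ converge fast to $\R^k\times N$. Put $\tau=-\log|t|$ and $G=\bar g+h$. Then
\[\partial_\tau G=G-2\,\ric(G)+\cL_{W-y/2}\,G.\]
We say that a time-dependent tensor is in $\cO(\gamma)$ if it is defined on a region $\{|y|\leq|t|^\eps\}$ with $\eps>0$, and each spatial derivative is bounded by $C|t|^{-\gamma}(1+|y|)^p$ for some $C,p$. We allow $\eps$ to decrease finitely many times. Note that $\cO(\gamma)\cO(\gamma')\subset\cO(\gamma+\gamma')$.

Let $D(G)^c=G^{ab}(\Gamma^c_{ab}-\bar\Gamma^c_{ab})$ be the DeTurck vector field. With $\Delta_f=\Delta-\frac12y\cdot\nabla$ we have
\begin{equation}\label{heq}
(\partial_\tau-L)h=Q(h)+\cL_{W-D(G)}G,\qquad Lh=\Delta_fh+2\,\Rm(h),
\end{equation}
where $Q$ is at least quadratic in $h,\nabla h,\nabla^2h$. On vector fields we put $L=\Delta_f+\frac12$.

On two-tensors, $L$ is nonpositive except on tensors $\sum\phi_ig_i$, where it acts by $\phi_i\mapsto\Delta_f\phi_i+\phi_i$. The first two nonzero eigenvalues of $-\Delta$ on $(S^m,g_i)$ are $\frac{m}{2(m-1)}\in(\frac12,1]$ and $\frac{m+1}{m-1}>1$. So the positive eigenvalues of $L$ are the following:
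\begin{itemize}
\item the eigenvalue $1$, with $\phi_i$ constant;
\item the eigenvalue $\frac12$, with $\phi_i$ linear in $y$;
\item eigenvalues in $(0,\frac12)$, with $\phi_i=\sum_j\phi_{ij}$, where $\phi_{ij}$ is a first spherical harmonic on $S^{m_j}$.
\end{itemize}

\begin{lemma}\label{modes}
Let $0<\gamma'<\gamma$.
\begin{itemize}
\item[(i)] If $F\in\cO(\gamma)$, then $(\partial_\tau-L)u=F$ has a solution $u\in\cO(\gamma')$.
\item[(ii)] If $u\in\cO(\gamma_0)$ with $\gamma_0>0$ and $(\partial_\tau-L)u\in\cO(\gamma)$, then $u=\sum e^{\lambda\tau}u_\lambda+\cO(\gamma')$. The sum is over the eigenvalues $\lambda\in[\gamma_0,\gamma']$, and $Lu_\lambda=\lambda u_\lambda$.
\end{itemize}
\end{lemma}

\textbf{Proof.} Multiply by a cutoff function of $|t|^{-\eps}y$. The errors are supported where $|y|\geq\frac12|t|^\eps$, so they lie in every class $\cO(\cdot)$. We may therefore work on all of $\R^k\times N$.

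The semigroup $e^{sL}$ is the product of Mehler's kernel and a heat kernel on $N$. Since $\nabla_y^2e^{s\Delta_f}=e^{-s}e^{s\Delta_f}\nabla_y^2$, it grows at most like $e^{\gamma's}$ on the complement of the eigenspaces with $\lambda>\gamma'$, as an operator between $C^j$ spaces with polynomial weights. To prove (i), use Duhamel's formula, integrating from $-\infty$ on this complement and from a fixed final time on the remaining finitely many modes. For (ii), subtract the solution given by (i) and expand the difference in eigenfunctions. \qed

\begin{proposition}\label{slopes}
There are $b_1,\dots,b_l\in\R^k$ such that, for any given large $J$, the embeddings $\Psi_t$ can be chosen to satisfy $W-D(G)\in\cO(J)$ and
\[h=e^{\tau/2}\sum(b_i\cdot y)\,g_i+\cO(\gamma)\qquad\text{for every }\gamma<1.\]
\end{proposition}

\textbf{Proof.} Replace $\Psi_t$ by $\Psi_t\circ\exp(Y)$ for a small vector field $Y$. Up to quadratic terms, this adds $\cL_Y\bar g$ to $h$ and $(\partial_\tau-L)Y$ to $W-D(G)$. By Lemma \ref{modes}(i), we can choose $Y$ so as to improve the decay exponent of $W-D(G)$ by a definite amount. After finitely many steps, $W-D(G)\in\cO(J)$.

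Now apply Lemma \ref{modes}(ii) repeatedly to \eqref{heq}. Either $h\in\cO(\frac12)$, or $h=e^{\lambda\tau}\sum\phi_{ij}g_i+\cO(\lambda')$ with $0<\lambda<\frac12$ and $\lambda'>\lambda$. Consider the second case. For $i\neq j$, the sectional curvature of a plane spanned by vectors tangent to $S^{m_i}$ and $S^{m_j}$ is
\[e^{\lambda\tau}\Big(\frac{\phi_{ij}}{4(m_j-1)}+\frac{\phi_{ji}}{4(m_i-1)}\Big)+o(e^{\lambda\tau}).\]
The expression in brackets is nonnegative and has mean zero. Its two terms depend on different variables, so $\phi_{ij}=\phi_{ji}=0$. The remaining tensor $\sum\phi_{ii}g_i$ equals $\cL_Y\bar g$ for a conformal gradient field $Y$ on the spheres with $LY=\lambda Y$. Composing with $\exp(-e^{\lambda\tau}Y)$ removes this term, and leaves $W-D(G)\in\cO(2\lambda)$. We then restore $W-D(G)\in\cO(J)$ as above, which does not reintroduce the term.

After finitely many steps we have $h\in\cO(\frac12)$ and $Q(h)\in\cO(1)$. Lemma \ref{modes}(ii) gives the expansion. Increasing $J$ later changes $h$ only by $\cO(1)$, so $b_i$ does not depend on $J$. \qed

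\medskip
From now on the embeddings are chosen in this way. The number $J$ is large, depending on the solutions under consideration. Exponents denoted by $C$ do not depend on $J$.

\begin{proposition}\label{difference}
If two solutions have the same slopes, then $h-h'=e^\tau\sum c_ig_i+\cO(\frac54)$ for constants $c_i$. If all $c_i$ vanish, then $h-h'\in\cO(J-1)$. Moreover, $\cL_Kh\in\cO(J-1)$ for each Killing field $K$ of $N$.
\end{proposition}

\textbf{Proof.} If $h-h'\in\cO(\gamma)$, then $Q(h)-Q(h')\in\cO(\gamma+\frac12)$. We know that $h-h'\in\cO(\gamma)$ for all $\gamma<1$, and $L$ has no eigenvalue above $1$. So the first two statements follow from Lemma \ref{modes}(ii). The same argument applies to $\cL_Kh$, because $L$ and $Q$ are $\sG$-equivariant. In this case $c_i=0$, since $\cL_Kh$ has average zero over $\sG$. \qed

\section{Rotational symmetry and proof of Theorem \ref{symmetry}}\label{sym}

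Let $M$ be compact and simply connected. Its curvature is bounded for $t\leq t_1$, so $\diam(M,g(t))\leq C|t|$ by Hamilton's distance estimate. Thus Proposition \ref{key} applies on $[-T,t_1]$ for large $T$.

Fix a small $\eps>0$ and put $U_t=\Psi_t(\{|y|<|t|^\eps\}\times N)$. A fixed point of $M$ moves with velocity $\frac12y-W$ in these coordinates. Hence $U_t\subset U_{t'}$ for $t'<t$, and each point of $U_t$ lies in $\{|y|<1\}$ at all very negative times. On $U_t$ we have $R\leq C/|t|$.

Let $K$ be a Killing field of $N$ and put $Z_t=(\Psi_t)_*K$. Then $|t|\,\partial_tZ_t$ corresponds to $\pm[K,W]$, which is in $\cO(J-1)$ by Proposition \ref{difference}. On $U_t$, the $C^4$ norms defined by $g(t)$ and by $g(t')$, $t'<t$, differ by at most a fixed power of $|t'|$. Therefore $Z_t$ converges as $t\to-\infty$ to a vector field $Z$ on $\bigcup U_t$, and
\begin{equation}\label{Zclose}
\|Z-Z_t\|_{C^4(U_t,g(t))}\leq|t|^{-J+C}.
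\end{equation}
The map $K\mapsto Z$ is a Lie algebra homomorphism.

We claim that $Z$ is a Killing field of $g(t_1)$ on $U_{t_1}$. Let $Y$ solve $\partial_tY=\Delta Y+\ric(Y)$ with $Y(-T)=\eta Z_{-T}$. Here $\eta$ is a cutoff function supported in $U_{-T}$ and equal to $1$ for $|y|\leq\frac12T^\eps$. Let $E$ be the complement of this latter region. Then $\cL_Yg$ solves the Lichnerowicz equation, and
\[|\cL_Yg(-T)|\leq T^{-J+C}+T^C1_E.\]
Constant paths in $U_{t_1}$ have bounded reduced length. So Proposition \ref{kernel}(iv) gives $\Pi\leq e^{-T^c}$ on $U_{t_1}\times[-T,t_1]$ for some $c>0$. By Proposition \ref{key} and interior estimates,
\[|\cL_Yg|+|\nabla\cL_Yg|\leq T^{-J+C}\quad\text{on }U'\times[-T,t_1]\]
for each $U'\Subset U_{t_1}$ and large $T$. Since $\partial_tY=\mathrm{div}(\cL_Yg)-\frac12\nabla\mathrm{tr}(\cL_Yg)$, we get $Y(t_1)\to Z$ on $U'$ as $T\to\infty$. The claim follows.

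The metric $g(t_1)$ is real analytic and $M$ is simply connected. So $Z$ extends to a global Killing field \cite{Nom}. It remains Killing at later times, so the extension does not depend on $t_1$. We obtain an isometric action of the universal cover of $\sG$.

At a point of $U_t$ near the center, the isotropy algebra contains a limit of conjugates of $\bigoplus\mathfrak{so}(m_i)$. By \eqref{Zclose} it is no larger, and the projection of the orbit to $N$ is a covering. Hence these orbits are standard copies of $N$, and the action descends to $\sG$. This proves Theorem \ref{symmetry}. \qed

\section{A priori estimates for solutions with rotational symmetry}\label{apriori}

We keep the assumptions of Section \ref{sym}. At time $t=-T$, we use $z\mapsto\Psi_t(T^{-1/2}z,\theta_0)$, with $\theta_0\in N$ fixed, as a chart of the base $B$. Let $o\in B$ be the point $z=0$. The functions $x_i$ and the metric $g_B$ are algebraic expressions in $g$ and the Killing fields. So Proposition \ref{slopes} and \eqref{Zclose} give, for a small $\eps>0$,
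\begin{equation}\label{bulk}
x_i=T+b_i\cdot z+O(T^{1/4}),\quad\nabla x_i=b_i+O(T^{-1/4}),\quad g_B=|dz|^2+O(T^{-3/4})
\end{equation}
for $|z|\leq T^{1/2+2\eps}$. At the center we have, for every $\delta>0$,
\begin{equation}\label{center}
x_i(o)=T+O(T^\delta),\qquad\nabla x_i(o)=b_i+O(T^{-1/2+\delta}).
\end{equation}
In particular $b_i\cdot b_j\leq0$ for $i\neq j$, by \eqref{signs}.

\begin{proposition}\label{coordinates}
There is a constant $C$ with the following property. For each very negative $t_1$ and each $\delta>0$, there is a $\sG$-invariant map $\zeta:M\to\R^k$ such that, at time $t_1$ and for all unit vectors $\xi$,
\[\big|\,|\nabla(\xi\cdot\zeta)|^2-1\big|\leq CR+\delta.\]
If $b_i\cdot\xi\geq0$ for all $i$, then in addition $\nabla^2(\xi\cdot\zeta)\geq-\delta g$.
\end{proposition}

\textbf{Proof.} Let $\zeta$ solve the heat equation on $[-T,t_1]$, with initial value the $\sG$-average of $\eta z$. Here $\eta$ and $E$ are as in Section \ref{sym}. Put $\zeta_\xi=\xi\cdot\zeta$. At time $-T$ and outside $E$, Proposition \ref{slopes} gives
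\[\nabla^2\zeta_\xi=\tfrac12\sum(b_i\cdot\xi)\,g_i+O(T^{-5/4}),\qquad\ric=\tfrac12\sum g_i+O(T^{-5/4}).\]
By the maximum principle and Proposition \ref{key}, for all $t\in[-T,t_1]$,
\[\pm\nabla^2\zeta_\xi\leq C\,\ric+CT^{-5/4}\big(g+2(t+T)\ric\big)+T^C\Pi^\gamma g.\]
If $b_i\cdot\xi\geq0$ for all $i$, the bound for $-\nabla^2\zeta_\xi$ holds without the term $C\,\ric$. Also $\Pi(\cdot,t_1)\leq e^{-T^c}$ on all of $M$, by Proposition \ref{kernel}(iv). This proves the last statement.

Since $\Box|\nabla\zeta_\xi|^2=-2|\nabla^2\zeta_\xi|^2$, we have, with $\nu_s=\nu_{p,t_1;s}$,
\[|\nabla\zeta_\xi|^2(p,t_1)=\int|\nabla\zeta_\xi|^2\,d\nu_{-T}-2\int_{-T}^{t_1}\int|\nabla^2\zeta_\xi|^2\,d\nu_s\,ds.\]
The first term tends to $1$ as $T\to\infty$. By Jensen's inequality, $\int\Pi^{2\gamma}d\nu_s\leq\Pi(p,t_1)^{2\gamma}$. So Proposition \ref{kernel}(i) bounds the second term by $CR(p,t_1)+o(1)$. \qed

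\begin{corollary}\label{polyhedron}
The indices split into disjoint sets $I$ with the following property. The spans of the families $(b_i)_{i\in I}$ are mutually orthogonal and add up to $\R^k$. Each family is either a single zero vector or the set of slopes of a non-obtuse simplex in its span.
\end{corollary}

\textbf{Proof.} Suppose that a unit vector $\xi$ satisfies $b_i\cdot\xi\geq0$ for all $i$. On a closed manifold, $\nabla^2\zeta_\xi\geq-\delta g$ forces $\nabla\zeta_\xi\to0$ as $\delta\to0$. This contradicts Proposition \ref{coordinates} at a point where $R$ is small. So no such $\xi$ exists.

Let the sets $I$ be the components of the graph in which $i$ and $j$ are joined if $b_i\cdot b_j<0$. By the Perron--Frobenius theorem, each family $(b_i)_{i\in I}$ is either independent or satisfies exactly one linear relation, which has positive coefficients. An independent family would produce a vector $\xi$ as above, and so would a failure to span $\R^k$. \qed

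\medskip
In particular, there are $\alpha_i>0$ with $\sum\alpha_i=1$ and $\sum\alpha_ib_i=0$. Moreover, for each unit vector $e$ there is an index $i$ with $b_i\cdot e\leq-c$.

\begin{corollary}\label{fat}
At time $-T$ we have $\diam(B)\leq CT$ and $\vol(B)\geq cT^k$.
\end{corollary}

\textbf{Proof.} The diameter bound was noted in Section \ref{sym}. By Proposition \ref{kernel}(iv), $R\leq C(T^{-1}+c^2)$ on the ball of radius $cT$ around $o$. If $c$ is small, the map $\zeta$ of Proposition \ref{coordinates} with $t_1=-T$ is therefore a local $2$-bi-Lipschitz diffeomorphism from this ball in $B$ to $\R^k$. By path lifting, its image contains a ball of radius $cT/4$. \qed

\begin{lemma}\label{concave}
Let $d=d_B(o,\cdot)$ at time $-T$. For each $\delta>0$ and large $T$,
\[\sum\alpha_i\log x_i\leq\log T+CT^{-1+2\delta}-c\,T^{-2}d^2\quad\text{on }B.\]
\end{lemma}

\textbf{Proof.} Consider a minimizing geodesic from $o$ with direction $e$. By concavity, $u_i\leq u_i(o)(1+a_id)$ along it, where $a_i=\frac{b_i\cdot e}{2T}+O(T^{-3/2+\delta})$ by \eqref{center}. We have $|a_id|\leq C$, so $\log(1+a_id)\leq a_id-c\,a_i^2d^2$. Now use $\sum\alpha_ia_i=O(T^{-3/2+\delta})$ and $\sum\alpha_ia_i^2\geq cT^{-2}$. \qed

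\section{Overview of the proof of Theorem \ref{uniqueness}}\label{overview}

We first define a truncation of $(M,g(-T))$. Let $r=T^{1/2+\eps}$, with $\eps$ as in \eqref{bulk}. For each $i$ with $b_i\neq0$, choose a smooth convex function $\omega_i$ on $[0,\infty)$ such that
\[\omega_i(0)=2(m_i-1)(T-2r),\qquad\omega_i(\varrho)=\varrho\ \text{ for }\varrho\geq2(m_i-1)(T-r).\]
We can arrange that $\omega_i'\geq T^{-1}$, and that the derivatives of $\omega_i$ of orders one to four are bounded independently of $T$. If $b_i=0$, let $\omega_i$ be the identity. Put $\chi_i=\omega_i^{-1}$ and $\psi_i=\chi_i(u_i^2)^{1/2}$. The \emph{truncation} $\hat M_T$ is the completion of the region $\{u_i^2>\omega_i(0)\text{ for all }i\}$ with the metric
\begin{equation}\label{truncation}
g_B+\sum_i\big(d\psi_i^2-du_i^2+\psi_i^2\,g_{S^{m_i}}\big),
\end{equation}
where $g_{S^{m}}$ is the metric of the unit sphere. The proof rests on two propositions.

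\begin{proposition}\label{localization}
For large $T$, the truncation $\hat M_T$ is a smooth closed manifold with nonnegative curvature operator. Fix a very negative time $t_1$. Then the Ricci flow starting from $\hat M_T$ at time $-T$ exists up to time $t_1$. At that time its curvature is bounded independently of $T$, and it is $(1+o(1))$-bi-Lipschitz to $(M,g(t_1))$ as $T\to\infty$.
\end{proposition}

\begin{proposition}\label{matching}
Suppose that two solutions have the same slopes and that the constants $c_i$ in Proposition \ref{difference} vanish. Then, for large $T$, their truncations are related by a $(1+T^{-2})$-bi-Lipschitz diffeomorphism.
\end{proposition}

We also need the following comparison principle.

\begin{lemma}[cf. \cite{LT}]\label{lipschitz}
Consider two closed Ricci flows, the second of which has nonnegative sectional curvature. A smooth map from the first to the second which is $1$-Lipschitz at the initial time is homotopic to a $1$-Lipschitz map at each later time.
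\end{lemma}

\textbf{Proof.} Evolve the map by the harmonic map heat flow. Let $\lambda_1\geq\lambda_2\geq\dots$ be the singular values of its differential. The Bochner formula gives
\[\Box\lambda_1^2\leq2\lambda_1^2\sum_jK_{1j}(\lambda_j^2-1)\]
in the barrier sense, where $K_{1j}\geq0$ are sectional curvatures of the target. Hence $\lambda_1\leq1$ is preserved, and the flow exists as long as both Ricci flows do. \qed

\medskip
We now prove Theorem \ref{uniqueness}, assuming these results and Theorem \ref{existence}. For each set $I$ in Corollary \ref{polyhedron}, choose a simplex solution with slopes $(b_i)_{i\in I}$, or a round sphere if the family is a zero vector. Let $M'$ be the product of these flows. It converges fast and has the same slopes as $M$.

In the coordinates $z$, the condition $W=D(G)$ is the Ricci--DeTurck equation for a time-independent product connection. It is therefore preserved by taking products, by translating $z$, and by shifting a factor in time. Translating by $z_0$ and shifting the factor $I$ by $t_I$ changes the constants $c_i$ by $\pm(t_I+b_i\cdot z_0)$ for $i\in I$. By Corollary \ref{polyhedron}, every vector in $\R^l$ has this form. So we may assume that all $c_i$ vanish.

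By Proposition \ref{matching}, there is a $1$-Lipschitz diffeomorphism from $\hat M_T'$ to a rescaling of $\hat M_T$ by a factor $1-O(T^{-2})$. This rescaling shifts the time $t_1$ by only $O(T^{-1})$. We apply Lemma \ref{lipschitz} and Proposition \ref{localization}, and let $T\to\infty$. This gives a surjective $1$-Lipschitz map $(M',g'(t_1))\to(M,g(t_1))$. In the same way we obtain one in the opposite direction.

A surjective $1$-Lipschitz self-map of a compact metric space is an isometry. Hence the two time slices are isometric. An isometry at time $t_1$ remains one at later times. Letting $t_1\to-\infty$ and using compactness, we conclude that the two flows are isometric. Since the choice of the factors of $M'$ was arbitrary, this proves both statements of Theorem \ref{uniqueness}. \qed

\medskip
\textbf{Proof of Corollary \ref{classification}.} A product with more than one factor is not a sphere. Rescaling the flow multiplies all slopes by a constant. It remains to see that the slopes are isometry invariants, up to $O(k)$ and permutations of spheres of equal dimension. By Proposition \ref{kernel}(iv), an isometry of solutions induces an isometry of the limits $\R^k\times N$. By Proposition \ref{slopes}, the derivative of the sectional curvature of $S^{m_i}$ in the directions of $\R^k$, multiplied by $|t|^2$, converges to $-b_i/(2m_i-2)$. This is a component of $\nabla\Rm$, so it is preserved. Finally, $n=k+\sum m_i\geq3k+2\geq5$, and every $n\geq5$ occurs with $k=1$. \qed

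\section{Cutting off the tip regions and proof of Propositions \ref{localization} and \ref{matching}}\label{cutting}

We begin by modifying a single sphere.

\begin{lemma}\label{cut}
Let $(M,g)$ be closed and rotationally symmetric, with nonnegative curvature operator. Let $u$ be the radius of one of the spheres $S^m$, and put $v=u^2$ and $q=|\nabla u|^2$. Let $\omega$ be smooth, convex and increasing, with $\omega(\varrho)=\varrho$ for $\varrho\geq v_0$. Assume that $|\Rm|$, $v_0$, $1/\omega'$ and $\omega''$ are at most $T^A$, and that $q\geq T^{-A}$ on $\{0<v\leq v_0\}$.

For $s\in[0,1]$ put $\omega_s(\varrho)=(1-s)\varrho+s\,\omega(\varrho)$, $\chi=\omega_s^{-1}$ and $\psi=\chi(u^2)^{1/2}$. Then the completions of the metrics
\[g+d\psi^2-du^2+(\psi^2-u^2)\,g_{S^m}\quad\text{on }\{v>\omega_s(0)\}\]
are isometric to a smooth family of metrics $g_s$ on $M$. These have nonnegative curvature operator and satisfy $|\Rm(g_s)|\leq T^C$ and $|\partial_sg_s|\leq T^C1_{\{v\leq v_0\}}$.
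\end{lemma}

\textbf{Proof.} The function $v$ has no critical points in $\{0<v\leq v_0\}$. So the flow of $\nabla v/|\nabla v|^2$ identifies $\{v\leq v_0\}$ with a disk bundle over $F=\{v=0\}$. Its fiber coordinate $X\in\R^{m+1}$ is defined up to sign and satisfies $|X|=u$. In these coordinates
\[g=|dX|^2+a\,dv^2+g^F_v,\qquad a=\frac{1-q}{4vq},\]
where $g_v^F$ is a family of metrics on $F$. By Whitney's theorem on even functions, $a$ and $g^F_v$ are smooth in $v$ up to $v=0$. With $\varrho=|X|^2$, define
\[g_s=|dX|^2+\omega_s'(\varrho)^2\,a|_{v=\omega_s(\varrho)}\,d\varrho^2+g^F_{\omega_s(\varrho)},\]
and let $g_s=g$ outside the disk bundle. This is smooth, and the substitution $v=\omega_s(\varrho)$ identifies it with the metric in the statement.

The quantities $(1-q)/v$ and $\nabla^2u/u$ are curvatures of $g$. Here and below, the Hessian is taken on the quotient by $SO(m+1)$. Hence $a$, $v\,\partial_va$ and $\partial_vg^F_v$ are bounded by $Cq^{-2}|\Rm|$. Since $|d\varrho|^2\leq4\varrho\leq4\omega_s(\varrho)$, the bound for $\partial_sg_s$ follows.

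We have $\chi'\geq1$, $\chi''\leq0$ and $\chi(v)\leq v$. Regard $\psi$ as a function of $u$. Then
\[\psi\psi'=u\chi'\geq u,\qquad\psi'\geq1,\qquad\psi\psi''=\chi'+2v\chi''-\psi'^2\leq0.\]
Write $g=g'+u^2g_{S^m}$. The new metric is $\tilde g'+\psi^2g_{S^m}$, where $\tilde g'=g'+\mu\,du^2$ and $\mu=\psi'^2-1$. This is the metric of a graph over $g'$. With $H=1+\mu q$, the Gauss equation and a direct computation give
\begin{align*}
\Rm_{\tilde g'}&=\Rm_{g'}+H^{-1}\big(\mu\,\nabla^2u\wedge\nabla^2u+\mu'\,\nabla^2u\wedge du^2\big),\\
\tilde\nabla^2\psi&=H^{-1}\big(\psi'\,\nabla^2u+\psi''(1-q)\,du^2\big),\\
1-|\tilde\nabla\psi|^2&=H^{-1}(1-q).
\end{align*}
Here $\wedge$ is half the Kulkarni--Nomizu product. Since $\nabla^2u\leq0$ and $\mu'\leq0$, all three blocks of the curvature operator are nonnegative. For the upper bound we use
\[H\geq q\psi'^2,\qquad|du|^2_{\tilde g'}\leq\psi'^{-2},\qquad\psi|\psi''|\leq\psi'^2(1+2v|\chi''|).\]
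These show that each block is bounded by $Cq^{-1}|\Rm|\,(1+v|\Rm|+v|\chi''|)$ on $\{v\leq v_0\}$. \qed

\medskip
\textbf{Proof of Proposition \ref{localization}.} For each $i$ with $b_i\neq0$, apply Lemma \ref{cut} to the $i$-th sphere, with $\omega=\omega_i$ and a parameter $s_i\in[0,1]$. The result is given by a formula of the type \eqref{truncation}, so it does not depend on the order of the cuts. Its base is the convex subset $\{x_i\geq T-D_i\}$ of $B$, where $D_i=T-s_i(T-2r)$, equipped with a metric that is at least $g_B$.

The additional terms in this metric have the form $d\rho_i^2$, where $\rho_i$ is concave on $B$ and has oscillation at most $C\sqrt T$. So each cut increases the length of a $g_B$-geodesic by at most $C\sqrt T$, and all these bases have diameter at most $CT$. The lower bound for $q$ required in each cut now follows from the concavity of $u_i$, since $x_i(o)\geq T-\frac12r$.

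We join $s=(0,\dots,0)$ to $s=(1,\dots,1)$ by a monotone path. We choose it so that one coordinate moves at a time, and so that the numbers $D_i$ stay within a factor $2$ of a common value $D\geq2r$. On each segment we regard the moving cut as the last one. We obtain a path of metrics from $g(-T)$ to $\hat M_T$ with nonnegative curvature operator. Their curvature is at most $T^C$. The velocity of the path is at most $T^C1_E$, where $E$ is the set on which $x_i\leq T-r$ for some $i$ with $b_i\neq0$.

\emph{Step 1: Noncollapsing.} Along each geodesic from $o$, some $u_i$ with $b_i\neq0$ decreases at rate at least $cT^{-1/2}$, by \eqref{center} and concavity. So the base has diameter at most $CD$. By concavity it also contains the contraction of $B$ towards $o$ by the factor $cD/T$. By Bishop--Gromov comparison and Corollary \ref{fat}, its volume is at least $cD^k$. Since $D^2\gg T$, Proposition \ref{entropy} shows that the Ricci flows from these metrics are $\kappa'$-noncollapsed on scales below $\sqrt T$ up to time $t_1$, with $\kappa'$ independent of $T$ and $s$.

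\emph{Step 2: Location of the heat kernel.} Suppose that one of these flows exists up to time $t_1$. Let $\nu_{t'}=\nu_{p,t;t'}$, where $t\in[t_1-1,t_1]$ and $p$ is arbitrary. Let $\hat x_i$ denote the warping functions of this flow. By \eqref{xeq} and Jensen's inequality, $\exp\int\log\hat x_i\,d\nu_{t'}$ grows at rate at least $1$ as $t'$ decreases. Therefore
\[\int\log\hat x_i\,d\nu_{-T}\geq\log(t+T).\]
At time $-T$ we have $\hat x_i\leq x_i$. So Lemma \ref{concave} gives $\int d^2\,d\nu_{-T}\leq CT^{1+2\delta}$. The function $d$ is $1$-Lipschitz for the modified metric, and $d\geq cr$ on $E$ by \eqref{bulk}. We take $\delta<\eps$ and apply Proposition \ref{kernel}(ii). This gives $\Pi(p,t)\leq e^{-T^c}$.

\emph{Step 3: Continuity argument.} Let $\Lambda=\max R_{g(t_1)}$. Consider the longest initial part of the path along which the flow exists up to time $t_1$ and satisfies $R(\cdot,t_1)\leq2\Lambda$. On this part we have $R\leq T^C$ on $[-T,t_1]$. Indeed, this follows from the initial bound for a short time, and from the Harnack inequality afterwards.

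By Steps 1 and 2 and Proposition \ref{key}, the solution of the Lichnerowicz equation whose initial value is the velocity of the path is bounded by $T^Ce^{-\gamma T^c}$ on $[t_1-1,t_1]$. By interior estimates, so are its first two derivatives at time $t_1$. Hence, modulo diffeomorphisms, the metric at time $t_1$ moves along the path with speed $o(1)$ in $C^2$. The path has length at most $l$. So the metric stays $(1+o(1))$-bi-Lipschitz to $g(t_1)$, and $R(\cdot,t_1)\leq\Lambda+o(1)$. For large $T$, the part under consideration is therefore the whole path. \qed

\medskip
\textbf{Proof of Proposition \ref{matching}.} By Step 1, the base of $\hat M_T$ lies in $\{|z|\leq Cr\}$. So $\hat M_T$ is the submanifold
\[\big\{(z,X_1,\dots,X_l):|X_i|^2=\chi_i(u_i(z)^2)\text{ for all }i\big\}\subset\R^k\times\prod\R^{m_i+1},\]
with the metric induced by $g_B-\sum du_i^2+\sum|dX_i|^2$. We extend $\chi_i$ slightly, with negative values, to make sense of nearby submanifolds. By \eqref{bulk}, the ambient metric is close to the Euclidean one.

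At any point of $\hat M_T$, the indices with $|X_i|\leq1$ do not include a whole set $I$ of Corollary \ref{polyhedron}. This is because a convex combination of the $x_i$, $i\in I$, equals $T+O(T^{1/4})$. So the corresponding $b_i$ are linearly independent. Hence the differential of the defining equations has a right inverse of norm at most $T^C$.

By Proposition \ref{difference} and \eqref{Zclose}, the defining equations and the ambient metrics of the two solutions differ by at most $T^{-J+C}$ in $C^2$. The implicit function theorem then gives a $(1+T^{-J+C})$-bi-Lipschitz diffeomorphism between the two submanifolds. \qed

\section{Construction of the simplex solutions and proof of Theorem \ref{existence}}\label{construction}

Let $b_1,\dots,b_{k+1}$ be the slopes of a non-obtuse simplex. As before, $\sum\alpha_ib_i=0$ with $\alpha_i>0$ and $\sum\alpha_i=1$. Consider the intersection of paraboloids
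\[\Sigma_T=\big\{(z,X):|X_i|^2=2(m_i-1)(T+b_i\cdot z)\text{ for all }i\big\}\subset\R^k\times\prod\R^{m_i+1}\]
with the induced metric. It is a graph over an ellipsoid in the $X$ variables, so it is diffeomorphic to $S^n$. It is rotationally symmetric, with $x_i=T+b_i\cdot z$. For a unit vector $\xi$ we write $z_\xi=\xi\cdot z$.

\begin{lemma}\label{quadrics}
$\Sigma_T$ has positive curvature operator. Moreover, with $C$ independent of $T$,
\[\pm\nabla^2z_\xi\leq C\,\ric,\qquad0\leq1-|\nabla z_\xi|^2\leq CR.\]
\end{lemma}

\textbf{Proof.} Put $\beta_i=(m_i-1)b_i$. The normal vectors $(-\beta_i,X_i)$ have the Gram matrix $\Gamma_{ij}=\beta_i\cdot\beta_j+|X_i|^2\delta_{ij}$. It is positive definite and irreducible, and its off-diagonal entries are nonpositive. So all entries $\Gamma^{ij}$ of its inverse are positive. Let $P_i$ be the restriction of $|dX_i|^2$ to $\Sigma_T$. Then
\[\Rm=\sum\Gamma^{ij}P_i\wedge P_j,\qquad\nabla^2z_\xi=\sum\Gamma^{ij}(\beta_j\cdot\xi)P_i,\]
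\[1-|\nabla z_\xi|^2=\sum\Gamma^{ij}(\beta_i\cdot\xi)(\beta_j\cdot\xi).\]
Since $\sum P_i$ is positive definite, $\Rm>0$. Given a unit vector $v$ and an index $j$, there is a unit vector $e\perp v$ tangent to the $j$-th sphere, because $m_j\geq2$. The plane spanned by $v$ and $e$ has curvature $\sum_i\Gamma^{ij}P_i(v,v)$. Hence $\ric\geq\sum_i\Gamma^{ij}P_i$ for each $j$, and $R\geq\Gamma^{ij}$ for all $i,j$. The two estimates follow. \qed

\medskip
By \cite{BW}, the Ricci flow from $\Sigma_T$ shrinks to a round point. We translate time so that it is defined on $[-T',0)$. Initially $\sum\alpha_ix_i=T$, so $T'\leq T$ by \eqref{xeq}. The base of $\Sigma_T$ has diameter at most $CT$ and volume at least $cT^k$. By Proposition \ref{entropy}, the flows are uniformly noncollapsed on scales below $\sqrt T$. All constants below are independent of $T$.

Let $\nu_t$ be a limit of conjugate heat kernels based at times tending to $0$. Since $\Box x_i^j\geq-C_jx_i^{j-1}$ and $x_i\to0$ as $t\to0$, we have
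\begin{equation}\label{moments}
\int x_i^j\,d\nu_t\leq C_j|t|^j.
\end{equation}
In particular $T'\geq cT$.

Let $\zeta$ solve the heat equation with initial value $z$. The inequalities of Lemma \ref{quadrics} are preserved:
\begin{equation}\label{preserved}
\pm\nabla^2\zeta_\xi\leq C\,\ric,\qquad0\leq1-|\nabla\zeta_\xi|^2\leq CR.
\end{equation}
The first holds because both sides solve the Lichnerowicz equation. The second then follows from $\Box|\nabla\zeta_\xi|^2=-2|\nabla^2\zeta_\xi|^2$ and $\Box R=2|\ric|^2$.

Where $R$ is below a fixed constant, the gradients $\nabla\zeta_\xi$ form a nearly orthonormal frame of the base. For a unit vector $e$ tangent to the $i$-th sphere, $\nabla^2\zeta_\xi(e,e)=\frac12\langle\nabla\zeta_\xi,\nabla\log x_i\rangle$. So at such points
\begin{equation}\label{logx}
|\nabla\log x_i|\leq CR.
\end{equation}

\begin{lemma}\label{tracking}
For $-T'/2\leq t_1\leq-1$ we have $\int x_i\,d\nu_{t_1}=|t_1|+O(|t_1|^{1/10})$ and
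\[\frac1{|t_1|}\int_{2t_1}^{t_1}\int|\nabla(x_i-b_i\cdot\zeta)|\,d\nu_t\,dt\leq C|t_1|^{-1/6}.\]
\end{lemma}

\textbf{Proof.} By \eqref{logx} and the bound $F_i\leq2$, we have $F_i\leq C(1+x_i)R^2$ everywhere. Let $s\leq-1$. In what follows, time integrals are restricted to $[-T',0)$. By Proposition \ref{kernel}(i), $\int_{2s}^s\int R^2\,d\nu\,dt\leq C/|s|$. By \eqref{moments}, the set $\{x_i\geq|s|^{11/10}\}$ has measure at most $C|s|^{-2}$ at these times. Hence
\[\int_{2s}^s\int F_i\,d\nu_t\,dt\leq C|s|^{1/10},\qquad\int_{2s}^s\|F_i\|_{L^{4/3}(\nu_t)}\,dt\leq C|s|^{1/3},\]
where the second bound uses $F_i\leq2$ and H\"older's inequality. The first bound and \eqref{xeq} give the first statement.

The function $w=x_i-b_i\cdot\zeta+t$ is constant at the initial time and satisfies $\Box w=-F_i$. Duhamel's formula, Proposition \ref{kernel}(iii) and Jensen's inequality give
\[\int|\nabla w|\,d\nu_t\leq C\int_{-T'}^t(t-s)^{-1/2}\|F_i\|_{L^{4/3}(\nu_s)}\,ds.\]
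Average over $t\in[2t_1,t_1]$ and sum over dyadic intervals in $s$. \qed

\medskip
Fix a very negative $t_1$. By Lemma \ref{tracking}, \eqref{moments} and Proposition \ref{kernel}(i), there is a point at some time in $[2t_1,t_1]$ where
\[R\leq C|t_1|^{-1},\qquad x_i\leq C|t_1|,\qquad|\nabla(x_i-b_i\cdot\zeta)|\leq C|t_1|^{-1/6}\]
for all $i$. Along every geodesic of the base that starts there, some $u_i$ decreases at rate at least $c|t_1|^{-1/2}$. Since $u_i$ is concave and nonnegative, the diameter at this time is at most $C|t_1|$. Proposition \ref{compactness}, applied at a point with $R=1$ if there is one, now bounds the curvature at this time independently of $T$. The Harnack inequality bounds it at earlier times.

Consequently, as $T\to\infty$, a subsequence converges on $(-\infty,2t_1]$ to a rotationally symmetric $\kappa$-solution on $S^n$. Its holonomy group is $SO(n)$, so its curvature operator is positive by the strong maximum principle. We normalize $\zeta$ by $\int\zeta\,d\nu_t=0$. Then $\zeta$ and $\nu_t$ converge as well, and the estimates above hold in the limit.

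It remains to verify Definition \ref{fast}. Let $q_t$ be a point at time $t$ whose reduced distance from a fixed base point is at most $\frac n2$. Put $\varrho=1+|t|^{-1/2}d(q_t,\cdot)$. By Proposition \ref{kernel}(iv), $R\leq C\varrho^2/|t|$, and $\varrho$ has Gaussian tails with respect to $\nu_t$. By \eqref{preserved} and \eqref{logx},
\[|\nabla^2\zeta_\xi|+|\nabla\log x_i|+\big(1-|\nabla\zeta_\xi|^2\big)\leq C\varrho^2|t|^{-1}\qquad\text{for }\varrho\leq|t|^{1/10}.\]
Interior estimates for $\nabla^2\zeta$ give the corresponding bounds for higher derivatives. Each derivative costs a factor $\varrho|t|^{-1/2}$. The normalization of $\zeta$ and Lemma \ref{tracking} then give
\[|\zeta(q_t)|\leq C|t|^{1/2},\qquad x_i(q_t)=|t|+O(|t|^{1/2}).\]
Define $\Psi_t$ by using $y=|t|^{-1/2}\zeta$ as a coordinate on the base near $q_t$, together with the time-independent identification of the orbits with $N$. Then $h\in\cO(\frac12)$. Since $\partial_t\zeta=\Delta\zeta$, we also have $W\in\cO(\frac12)$. So the solution converges fast.

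All coordinate changes in Proposition \ref{slopes} can now be chosen $\sG$-equivariant. So on bounded sets in $y$, the gradient of $x_i$ converges to the $i$-th slope. By Lemma \ref{tracking}, this slope is $b_i$.

Finally, Corollary \ref{fat} shows that the diameter is comparable to $|t|$. If $\max R(\cdot,t)$, which is monotone, tended to zero as $t\to-\infty$, then Hamilton's distance estimate would give $\diam=o(|t|)$. This completes the proof of Theorem \ref{existence}. \qed

\appendix
\section{The entropy of rotationally symmetric metrics}

\begin{proposition}\label{entropy}
Let $M$ be closed and rotationally symmetric, with nonnegative curvature operator. Suppose that $\diam(B)\leq D$ and $\vol(B)\geq c_0D^k$. Then Perelman's entropy satisfies $\mu(g,\tau)\geq-C(n,c_0)$ for $0<\tau\leq D^2$. Hence the Ricci flow from $g$ is $\kappa(n,c_0)$-noncollapsed on scales below $D/2$ for a time $D^2/2$, as long as it exists.
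\end{proposition}

\textbf{Proof.} Let $\int_Mf^2=1$. For $b\in B$ let $a(b)^2$ be the integral of $f^2$ over the orbit $N_b$. Put $\mathcal E=\int_M(|\nabla f|^2+f^2\sum u_i^{-2})$. Since $|\nabla u_i|\leq1$, we have $\int_B|\nabla a|^2\leq C\mathcal E$.

The base is nonnegatively curved and its balls of radius $\varrho\leq D$ have volume at least $c\varrho^k$. So its Neumann heat kernel is bounded by $C\tau^{-k/2}$ for $\tau\leq D^2$. This gives the logarithmic Sobolev inequality
\[\int_Ba^2\log a^2\leq C\tau\mathcal E-\tfrac k2\log\tau+C.\]
The entropy of a product of round spheres of dimension at least two is bounded below, uniformly in the radii and the scale. Applying this on each orbit gives
\[\int_Mf^2\log(f^2/a^2)\leq C\tau\mathcal E-\tfrac{n-k}2\log\tau+C.\]
Next, multiply \eqref{ricci} by $f^2$ and integrate by parts. We obtain
\[(m_i-1)\int_Mu_i^{-2}f^2\leq\int_MRf^2+2\int_Mu_i^{-1}|f||\nabla f|.\]
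Hence $\mathcal E\leq C\int_M(|\nabla f|^2+Rf^2)$. Adding the two logarithmic inequalities, with $\tau$ replaced by a small multiple of $\tau$, proves the entropy bound. The last statement is \cite[Section 4]{Per1}. \qed

\begin{thebibliography}{99}
\bibitem{ABDS} S.~Angenent, S.~Brendle, P.~Daskalopoulos, N.~Sesum, \emph{Unique asymptotics of compact ancient solutions to three-dimensional Ricci flow}, Comm. Pure Appl. Math. 75 (2022).
\bibitem{Bam} R.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem{BCW} R.~Bamler, E.~Cabezas-Rivas, B.~Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).
\bibitem{BK} R.~Bamler, B.~Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).
\bibitem{BL1} R.~Bamler, Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.
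\bibitem{BL2} R.~Bamler, Y.~Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.
\bibitem{BW} C.~B\"ohm, B.~Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).
\bibitem{BLT} T.~Bourni, M.~Langford, G.~Tinaglia, \emph{Ancient mean curvature flows out of polytopes}, Geom. Topol. 26 (2022).
\bibitem{Bre} S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).
\bibitem{BDNS} S.~Brendle, P.~Daskalopoulos, K.~Naff, N.~Sesum, \emph{Uniqueness of compact ancient solutions to the higher dimensional Ricci flow}, arXiv:2102.07180.
\bibitem{BDS} S.~Brendle, P.~Daskalopoulos, N.~Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).
\bibitem{BN} S.~Brendle, K.~Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).
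\bibitem{BP} V.~Buchstaber, T.~Panov, \emph{Toric topology}, American Mathematical Society, 2015.
\bibitem{But} T.~Buttsworth, \emph{$SO(2)\times SO(3)$-invariant Ricci solitons and ancient flows on $S^4$}, J. London Math. Soc. 106 (2022).
\bibitem{CDZ} B.~Choi, W.~Du, Z.~Zhao, \emph{Classification of ancient ovals in higher dimensional mean curvature flow}, arXiv:2601.09441.
\bibitem{CH} K.~Choi, R.~Haslhofer, \emph{Ancient cylindrical flows with fast or slow convergence}, arXiv:2608.30787.
\bibitem{DDSZ} P.~Daskalopoulos, W.~Du, N.~Sesum, Z.~Zhao, \emph{Unique asymptotics of $SO(k)\times SO(n-k+1)$ symmetric ancient ovals of Ricci flow}, arXiv:2607.03383.
\bibitem{Deng} Y.~Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.
\bibitem{Fang} H.~Fang, \emph{$O(3)$-symmetry of four-dimensional steady Ricci solitons}, arXiv:2610.36563.
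\bibitem{Ham} R.~Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. 37 (1993).
\bibitem{Has} R.~Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, J. Reine Angew. Math. 811 (2024).
\bibitem{Heb} A.~G.~Hebbar, \emph{$\kappa$-solutions with the round cylinder as an asymptotic shrinker}, arXiv:2605.14905.
\bibitem{HN} H.-J.~Hein, A.~Naber, \emph{New logarithmic Sobolev inequalities and an $\eps$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{Lai} Y.~Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024).
\bibitem{LT} M.-C.~Lee, L.-F.~Tam, \emph{Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.
\bibitem{MW} O.~Munteanu, J.~Wang, \emph{Positively curved shrinking Ricci solitons are compact}, J. Differential Geom. 106 (2017).
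\bibitem{Nom} K.~Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960).
\bibitem{Per1} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Per2} G.~Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
\bibitem{Zha} Y.~Zhang, \emph{Entropy, noncollapsing, and a gap theorem for ancient solutions to the Ricci flow}, Comm. Anal. Geom. 29 (2021).
\end{thebibliography}

\end{document}
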